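\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\M}{\mathsf M}
\newcommand{\N}{\mathsf N}
\newcommand{\RR}{\mathcal R}
\newcommand{\FF}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\ee}{\mathbf e}
\newcommand{\dense}{\mathsf D_\infty}
\DeclareMathOperator{\OS}{OS}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rank}{rank}

\title{Vanishing results for the Aomoto complex of matroids via flacets}
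\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the Bailet--Yoshinaga vanishing theorem for the Aomoto complex
from real arrangements to all matroids, over any commutative ring.
Our hypothesis is weaker, and it is necessary and sufficient for the forms
without pole at infinity to compute the cohomology.

In characteristic zero we prove a stronger vanishing theorem. We also show
that the Aomoto Betti numbers of a connected matroid depend only on which
flacets have weight zero. Hence, in characteristic zero, all resonance
varieties of all matroids are unions of rational linear subspaces.
\end{abstract}

\tableofcontents

\section{Introduction}

Hypergeometric integrals in several variables are periods of rank one local
systems on complements of hyperplane arrangements. Their theory is simplest
when the twisted cohomology lies in a single degree, and one would like to
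read off from the weights when this happens. We study this question for the
linearization of twisted cohomology, the Aomoto complex.

Let $\{H_1,\dots,H_n\}$ be an essential affine arrangement in $\C^\ell$ with
complement $U$, and let $H_0$ be the hyperplane at infinity. These
hyperplanes define a matroid $\M$ of rank $\ell+1$ on $E=\{0,\dots,n\}$.
Dense edges correspond to nonempty proper connected flats, and $|\chi(U)|$
is the beta invariant $\beta(\M)$. A \emph{weight} in a commutative ring $R$
is a vector $\lambda\in R^E$ with $\lambda_E=0$, where
$\lambda_S=\sum_{i\in S}\lambda_i$. Multiplication by
$\omega_\lambda=\sum_{i=1}^n\lambda_ie_i$ turns the affine Orlik--Solomon
algebra into the Aomoto complex, whose cohomology we denote by
$H^k(\M,\lambda)$. This makes sense for every loopless matroid.

Yuzvinsky \cite{yuz} showed that over a field the cohomology is concentrated
in degree $\ell$ if all dense edges have nonzero weight. For local systems,
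Cohen, Dimca and Orlik \cite{cdo} found that it suffices to consider the
dense edges in $H_0$. (See \cite{lmw} for integral local systems.) Bailet
and Yoshinaga used chambers to prove the analogue for the Aomoto complex.

\begin{theorem}[\cite{by}]\label{thm:by}
Assume that the arrangement is real, and that $\lambda_F\in R^\times$ for
every connected flat $F$ with $0\in F\ne E$. Then $H^k(\M,\lambda)=0$ for
$k\neq\ell$, and $H^\ell(\M,\lambda)\simeq R^{\beta(\M)}$.
\end{theorem}

Xie has recently weakened the Cohen--Dimca--Orlik condition. Call a nonempty
family $\mathcal B$ of subsets of $E$ \emph{balanced} if there are real
numbers $m_F>0$ such that $\sum_{F\in\mathcal B,\,F\ni i}m_F=1$ for every
$i\in E$.

\begin{theorem}[{\cite[Theorem 1.4]{xie}}]\label{thm:xie}
Let $\LL$ be a complex rank one local system on $U$. If the dense edges with
trivial total monodromy contain no balanced family, then $H^k(U,\LL)=0$ for
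$k\ne\ell$.
\end{theorem}

By the comparison theorem of \cite{esv,stv}, applied to a small multiple of
$\lambda$, this gives a vanishing theorem for the Aomoto complex when $\M$
is realizable over $\C$ and $R=\C$.

Our results need no realizability, and they involve fewer flats. Following
\cite{fs}, a \emph{flacet} is a nonempty proper flat $F$ such that both
$\M|F$ and $\M/F$ are connected. We call it \emph{resonant} if
$\lambda_F\notin R^\times$. Let $K\simeq\Z^{\beta(\M)}$ be the group of top
degree forms without pole along $H_0$ (Definition \ref{def:K}). In the three
statements below, $\M$ is any connected loopless matroid.

\begin{theorem}[Theorem \ref{thm:A}]\label{thm:introA}
Over any commutative ring $R$, the following are equivalent.
\begin{itemize}
\item No flacet containing $0$ is resonant.
\item $H^k(\M,\lambda)=0$ for $k\ne\ell$, and
$K\otimes R\to H^\ell(\M,\lambda)$ is an isomorphism.
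\end{itemize}
\end{theorem}

\begin{theorem}[Theorem \ref{thm:B}]\label{thm:introB}
Let $R$ be a $\Q$-algebra. If the resonant flacets contain no balanced
family, then $H^k(\M,\lambda)=0$ for $k\neq\ell$. In general
$H^k(\M,\lambda)=0$ for $k<\ell-d$, where $d$ is the largest dimension of a
cone of the coarse Bergman fan each of whose rays belongs to a balanced
family of resonant flacets.
\end{theorem}

\begin{theorem}[Theorem \ref{thm:C}]\label{thm:introC}
Over a field of characteristic zero, the numbers $\dim H^k(\M,\lambda)$
depend only on $\M$ and on the set of resonant flacets.
\end{theorem}

The full form of Theorem \ref{thm:introA} covers disconnected matroids, and
it contains Theorem \ref{thm:by}. Already for real arrangements it applies
to weights for which Theorems \ref{thm:by} and \ref{thm:xie} give nothing,
whichever hyperplane is put at infinity (Example \ref{ex:octa}). The
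assumption on $R$ in Theorem \ref{thm:introB} cannot be dropped (Example
\ref{ex:fano}).

An equivalence like Theorem \ref{thm:introA} was proved by Yoshinaga
\cite{yos} for local systems on real line arrangements, with bounded
chambers in place of $K$. For oriented matroids and generic weights, Eur and
Lam \cite{el} obtained a basis of $H^\ell$ from the canonical forms of
bounded topes; see also \cite{pf} for forms without residue at infinity. Our
proof rests on a filtration of the Orlik--Solomon algebra. Its graded pieces
have the same shape as the terms in the formula of Denham and Udanshive
\cite{du} for the cohomology of Schubert matroids.

Theorem \ref{thm:introC} implies that resonance varieties are unions of
rational linear subspaces. This was known in degree one \cite{ly}, and in
all degrees for complex arrangements \cite{co,lib}; see the surveys
\cite{den,suc}. I know of no earlier proof in higher degrees for arbitrary
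matroids.

Theorems \ref{thm:introB} and \ref{thm:introC} are proved by carrying
classical arguments of K\"ahler geometry over to a finite dimensional model.
These arguments are the Akizuki--Nakano proof of Kodaira vanishing, the
$dd^c$-argument of \cite{dgms}, and the comparison of Higgs fields with
local systems \cite{sim,ara}. The model comes from \cite{ap,bdf}, and the
positivity from \cite{ahk,adh}. Laplacians on polarized Lefschetz modules
were used earlier in \cite{gna}.

In \S\ref{sec:prel} we fix notation and state the results that we quote. In
\S\ref{sec:results} we give the main theorems, formulate the two
propositions behind them, and deduce Theorem \ref{thm:introA}. The
propositions and the results in characteristic zero are proved in
\S\ref{sec:proofs}.

\section{Notations and Preliminaries}\label{sec:prel}

\subsection{Orlik--Solomon algebra and Aomoto complex}

Throughout, $\M$ is a loopless matroid of rank $\ell+1$ on the ordered set
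$E=\{0,\dots,n\}$, and $V_R$ is the module of weights in $R$.

The algebra $\OS(\M)$ is the exterior algebra over $\Z$ on $e_0,\dots,e_n$
modulo the elements $\partial e_C$, for $C$ a circuit. Here
$e_S=\prod_{i\in S}e_i$, and $\partial$ is the odd derivation with
$\partial e_i=1$. We use the following standard facts \cite{bj}. The map
$\partial$ descends to $\OS(\M)$, and $e_S=0$ for dependent $S$. There is a
decomposition $\OS(\M)=\bigoplus_X\OS_X$ over the flats $X$, where $\OS_X$
is spanned by the $e_S$ such that $S$ has closure $X$. Among these, the
monomials of the nbc sets (sets containing no broken circuit) form a basis
of $\OS_X$.

If $0$ lies in the closure of an nbc set, it lies in the set. Hence
$(e_0)=\bigoplus_{X\ni0}\OS_X$, and the affine Orlik--Solomon algebra is
\begin{equation}\label{eq:affine}
A=A(\M):=\OS(\M)/(e_0)\simeq\bigoplus_{X\not\ni0}\OS_X .
\end{equation}
It vanishes above degree $\ell$. We put
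$H^k(\M,\lambda)=H^k(A\otimes R,\omega_\lambda\wedge)$.

For a loopless matroid $\N$ on a subset $T\subseteq E$, let
$\OS(\N,\lambda)$ be the complex $\OS(\N)\otimes R$ with differential
$\sum_{i\in T}\lambda_ie_i\wedge$. It is the tensor product of the
corresponding complexes for the components of $\N$. The substitution
$e_i\mapsto e_i-e_0$ embeds $A$ in $\OS(\M)$, and
$\OS(\M)=A\oplus e_0A$. Applying this to $\N$, we get
\begin{equation}\label{eq:cone}
H^k(\OS(\N,\lambda))\simeq H^k(\N,\lambda)\oplus H^{k-1}(\N,\lambda)
\qquad\text{if $T\neq\emptyset$ and $\lambda_T=0$.}
\end{equation}

\begin{proposition}\label{prop:homotopy}
If $T'$ is a component of $\N$, then $\lambda_{T'}$ annihilates the
cohomology of $\OS(\N,\lambda)$.
\end{proposition}

\begin{proof}
Consider the odd derivation sending $e_i$ to $1$ for $i\in T'$ and to $0$
otherwise. It kills each $\partial e_C$, since a circuit lies in one
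component. Its anticommutator with the differential is $\lambda_{T'}$.
\end{proof}

Let $\dense$ be the set of connected flats $F$ with $0\in F\ne E$. For
$F\in\dense$, define the ideal
\[
\mathfrak a_F=(\lambda_T\mid T\text{ is a component of }\M/F)\subseteq R .
\]
It contains $\lambda_F=-\sum_T\lambda_T$, and it equals $(\lambda_F)$ if $F$
is a flacet.

\begin{proposition}\label{prop:flacet}
Let $\M$ be connected. Then $\mathfrak a_F=R$ for all $F\in\dense$ if and
only if $\lambda_G\in R^\times$ for all flacets $G\ni0$.
\end{proposition}

\begin{proof}
It suffices to show that $G=E\smallsetminus T$ is a flacet whenever
$F\in\dense$ and $T$ is a component of $\M/F$. The matroid $\M/G=(\M/F)|T$
is connected and loopless, so $G$ is a flat. If $\M|G$ is disconnected, it
has a component $S$ disjoint from $F$, and
$\rk G=\rk S+\rk(G\smallsetminus S)$. For $F\subseteq Y\subseteq G$ we have
$\rk(Y\cup T)=\rk Y+\rk_{\M/F}T$. Taking $Y=G$ and $Y=G\smallsetminus S$
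gives $\rk E=\rk S+\rk(E\smallsetminus S)$, a contradiction.
\end{proof}

\begin{definition}\label{def:K}
For a flat $F\ni0$, let $K_F\subseteq\OS(\M)$ be the kernel of $\partial$ on
the span of those $e_S$ for which $S\sqcup\{0\}$ is a basis of $F$. By
(\ref{eq:affine}) we also regard $K_F$ as a subgroup of $A^{\rk F-1}$. We
put $K=K_E$.
\end{definition}

The nbc subsets of $F\smallsetminus\{0\}$ form the reduced broken circuit
complex of $\M|F$, and $\partial$ acts on their monomials as the simplicial
boundary. So $K_F$ is the top reduced homology of this complex. By
\cite{bj}, the reduced homology is concentrated in top degree, and is free
of rank $\beta(\M|F)$. Thus
\begin{equation}\label{eq:beta}
\rank K_F=\beta(\M|F)=\sum_{0\notin X\subseteq F}(-1)^{\rk F-1-\rk X}\rank\OS_X .
\end{equation}
This number is nonzero exactly when $\M|F$ is connected \cite{cr}.

\subsection{Bergman fan and Gysin complex}\label{subsec:fan}

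In this subsection $\M$ is connected and $\ell\geq1$. Let $\FF$ be the set
of flacets. Put $N=\Z^E/\Z(1,\dots,1)$, and let $\ee_S\in N$ be the class of
the indicator vector of $S$. Then $V_\R$ is dual to $N_\R$, with
$\mu(\ee_S)=\mu_S$.

Let $\Delta$ be the outer normal fan in $N_\R$ of the base polytope of $\M$.
We recall the following from \cite[\S2]{fs}. The edges of the polytope are
parallel to differences of unit vectors. Each ray of $\Delta$ is spanned by
some $\ee_S$. The Bergman fan of $\M$ is the support of an
$\ell$-dimensional subfan of $\Delta$, the \emph{coarse Bergman fan}, whose
rays are spanned by the $\ee_F$ with $F\in\FF$.

Order the rays of $\Delta$ in any way, and perform star subdivisions along
them in this order. The resulting pulling triangulation $\Delta'$ is
simplicial and projective, and has the same rays as $\Delta$
\cite[\S11.1]{cls}. A cone $\gamma\in\Delta$ with first ray $\rho$ is
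subdivided by joining $\rho$ to the subdivided faces of $\gamma$ that do not
contain $\rho$.

\begin{proposition}
The fan $\Delta'$ is unimodular.
\end{proposition}

\begin{proof}
Let $\gamma'$ be a facet of $\gamma$ not containing $\rho=\R_{\ge0}\ee_S$.
The face of the polytope dual to $\gamma'$ has an edge which is not parallel
to the face dual to $\gamma$. This edge gives a linear form $w\mapsto
w_i-w_j$ that vanishes on $\gamma'$ but not on $\ee_S$. Its value on $\ee_S$
is therefore $\pm1$. Hence
$N\cap\R\gamma=(N\cap\R\gamma')\oplus\Z\ee_S$, where $\R\gamma$ denotes the
linear span. Now use induction on $\dim\gamma$.
\end{proof}

Let $\Sigma$ be the subfan of $\Delta'$ supported on the Bergman fan. We
identify its cones with subsets of $\FF$. Fix a strictly convex conewise
linear function on $\Delta'$, and let $c_F$ be its value on $\ee_F$. For
each $\tau\in\Sigma$ there is then $\mu\in V_\R$ such that
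\begin{equation}\label{eq:convex}
c_F=\mu_F\quad(F\in\tau),\qquad c_F>\mu_F\quad(F\in\FF\smallsetminus\tau).
\end{equation}

Take commuting variables $x_F$ and exterior variables $\theta_F$ for
$F\in\FF$, and write $x_\tau$, $\theta_\sigma$ for squarefree monomials. For
$\sigma\in\Sigma$ put
\[
\CH_\sigma=\R[x_F\mid F\in\FF]\Big/
\Big(x_\tau\ (\sigma\cup\tau\notin\Sigma),\ \sum_F\mu_Fx_F\ (\mu\in V_\R)\Big).
\]
The linear relations eliminate the $x_F$ with $F\in\sigma$, and this
identifies $\CH_\sigma$ with the Chow ring of the star fan of $\sigma$. The
element $L=\sum_Fc_Fx_F$ is a strictly convex class in each $\CH_\sigma$.

The fan of flags of flats of $\M$ is Lefschetz \cite{ahk}. This property
passes to star fans, and depends only on the support
\cite[Definition 1.5, Theorem 1.6]{adh}. For $\Sigma$ it says the following.

\begin{theorem}[\cite{ahk,adh}]\label{thm:HR}
Let $\sigma\in\Sigma$ and $m=\ell-|\sigma|$. Then $\CH_\sigma^j=0$ for
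$j>m$, and there is an isomorphism $\deg_\sigma:\CH^m_\sigma\to\R$ sending
$x_{\tau\smallsetminus\sigma}$ to $1$ for every maximal cone
$\tau\supseteq\sigma$. For $2i\le m$ the map
$L^{m-2i}:\CH^i_\sigma\to\CH_\sigma^{m-i}$ is bijective, and
$(-1)^i\deg_\sigma(L^{m-2i}\xi^2)>0$ for every nonzero $\xi\in\CH^i_\sigma$
which is primitive, that is, killed by $L^{m-2i+1}$.
\end{theorem}

Let $B$ be the quotient of $\C[x_F]\otimes\bigwedge(\theta_F)$ by the
elements $x_\tau\theta_\sigma$ with $\sigma\cup\tau\notin\Sigma$ and the
elements $\sum_F\mu_Fx_F$ with $\mu\in V_\R$. Thus
\[
B=\bigoplus_{\sigma\in\Sigma}(\CH_\sigma\otimes\C)\,\theta_\sigma .
\]
We give $\CH^j_\sigma\theta_\sigma$ the degree $2j+|\sigma|$. The operators
$a_F=\theta_F\wedge$ and $b_F=x_F\,\partial/\partial\theta_F$ preserve the
defining ideal and have degree one. They commute with every $x_G$. With
braces denoting anticommutators,
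\begin{equation}\label{eq:ab}
\{a_F,a_G\}=\{b_F,b_G\}=0,\qquad
\{a_F,b_G\}=\begin{cases}x_F&(F=G),\\0&(F\neq G).\end{cases}
\end{equation}
Up to sign, $a_F$ is the restriction map and $b_F$ is the Gysin map.

\begin{theorem}[\cite{zh,ap}]\label{thm:deligne}
There is an injective algebra homomorphism $\phi:A\otimes\C\to B$ with
$\phi(\omega_\lambda)=\sum_F\lambda_F\theta_F$ for $\lambda\in V_\C$. It is
a quasi-isomorphism from $(A\otimes\C,0)$ to $(B,\sum_Fb_F)$.
\end{theorem}

Indeed, Zharkov \cite{zh} identifies $A^p\otimes\R$ with $\bigwedge^pV_\R$
modulo the forms vanishing on all cones of the Bergman fan. A fan with this
support is homologically smooth, so the tropical Deligne resolution of Amini
and Piquerez \cite{ap} applies. It is the exact sequence
\[
0\to A^p\otimes\R\to\bigoplus_{|\sigma|=p}\CH^0_\sigma\to
\bigoplus_{|\sigma|=p-1}\CH^1_\sigma\to\dots\to\CH^p_\emptyset\to0,
\]
in which the first map evaluates a form on the generators of each $p$-cone
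and the others are signed Gysin maps.

For $u,v\in\C^\FF$ put
\[
D_{u,v}=\sum_F(u_Fa_F+v_Fb_F),\qquad\text{so that}\quad
D_{u,v}^2=\sum_Fu_Fv_Fx_F .
\]
Conjugation by an automorphism $\theta_F\mapsto s_F\theta_F$, with
$s_F\in\C^\times$, replaces $(u_F,v_F)$ by $(s_Fu_F,s_F^{-1}v_F)$. We call
this \emph{rescaling}.

\begin{proposition}\label{prop:model}
Let $\lambda\in V_\C$. If $u_Fv_F=\lambda_F$ and $v_F\ne0$ for all $F$, then
$H^k(B,D_{u,v})\simeq H^k(\M,\lambda)$ for all $k$.
\end{proposition}

\begin{proof}
After rescaling, $v_F=1$ and $u_F=\lambda_F$. Then $\phi$ is a chain map
from the Aomoto complex. Grade its cokernel by $p=j+|\sigma|$. The operator
$\sum b_F$ preserves $p$ and is exact on the cokernel, while
$\sum\lambda_Fa_F$ raises $p$. So the cokernel has a finite filtration with
acyclic quotients.
\end{proof}

\section{Main results and strategy}\label{sec:results}

\subsection{Main theorems}

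\begin{theorem}\label{thm:A}
Let $\M$ be a loopless matroid, $R$ a commutative ring with $1$, and
$\lambda\in V_R$. Let $\kappa:K\otimes R\to H^\ell(\M,\lambda)$ be the
natural map. The following are equivalent.
\begin{itemize}
\item[(a)] $\mathfrak a_F=R$ for every $F\in\dense$.
\item[(b)] $H^k(\M,\lambda)=0$ for $k\ne\ell$, and $\kappa$ is an
isomorphism. In particular $H^\ell(\M,\lambda)\simeq R^{\beta(\M)}$.
\item[(c)] $\kappa$ is surjective.
\end{itemize}
If $\M$ is connected, they hold if and only if $\lambda_F\in R^\times$ for
every flacet $F\ni0$.
\end{theorem}

Since $\lambda_F\in\mathfrak a_F$, this contains Theorem \ref{thm:by}. The
proof also gives information with no assumption on the weights.

\begin{corollary}\label{cor:A}
For $k<\ell$, the module $H^k(\M,\lambda)$ is annihilated by
\[
\prod_{r=1}^{k+1}\ \bigcap_{F\in\dense,\ \rk F=r}\mathfrak a_F ,
\]
an empty intersection being $R$. In particular, it vanishes if
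$\mathfrak a_F=R$ for all $F\in\dense$ of rank at most $k+1$. If $R$ is a
field, then
\[
\dim H^k(\M,\lambda)\le\sum_{F\in\dense,\ \mathfrak a_F=0}
\beta(\M|F)\,\dim H^{k+1-\rk F}(\OS(\M/F,\lambda)).
\]
\end{corollary}

For connected $\M$, let $\RR(\lambda)=\{F\in\FF\mid\lambda_F\notin
R^\times\}$, and let $\RR_0(\lambda)$ be the union of its balanced
subfamilies. Let $d(\lambda)$ be the largest dimension of a cone of the
coarse Bergman fan with all its rays in $\RR_0(\lambda)$. Thus
$d(\lambda)=0$ exactly when $\RR(\lambda)$ has no balanced subfamily.

\begin{theorem}\label{thm:B}
Let $\M$ be connected and let $R$ be a commutative $\Q$-algebra. Then
$H^k(\M,\lambda)=0$ for all $k<\ell-d(\lambda)$.
\end{theorem}

\begin{theorem}\label{thm:C}
Let $\M$ be connected and let $R$ be a field of characteristic zero. If
$\RR(\lambda)=\RR(\lambda')$, then
$\dim H^k(\M,\lambda)=\dim H^k(\M,\lambda')$ for all $k$.
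\end{theorem}

\begin{corollary}\label{cor:linear}
Let $\M$ be any loopless matroid and $R$ a field of characteristic zero.
For all $k$ and $s$, the resonance variety
$\{\lambda\in V_R\mid\dim H^k(\M,\lambda)\ge s\}$ is a finite union of
linear subspaces, each defined by equations $\lambda_F=0$ with $F$ a
connected flat.
\end{corollary}

\begin{proof}
Partition $V_R$ according to which connected flats have weight zero. For a
component $\N$ of $\M$, the Betti numbers of $\OS(\N,\lambda)$ are constant
on each part, by Proposition \ref{prop:homotopy}, (\ref{eq:cone}) and
Theorem \ref{thm:C}. By the K\"unneth formula and (\ref{eq:cone}), so are
the numbers $\dim H^k(\M,\lambda)$. The resonance variety is Zariski closed,
so it is the union of the closures of some parts. These closures are
subspaces of the stated form.
\end{proof}

\begin{remark}\label{rem:ps}
Let $\M$ come from a complex arrangement, let $\lambda\in V_{\F_p}$, and let
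$\LL$ have monodromy $\exp(2\pi\sqrt{-1}\lambda_i/p)$ around $H_i$. Papadima
and Suciu \cite{ps} proved
$\dim_\C H^k(U,\LL)\le\dim_{\F_p}H^k(\M,\lambda)$. So condition (a) of
Theorem \ref{thm:A} also gives $H^k(U,\LL)=0$ for $k\neq\ell$. We make no
claim about general local systems.
\end{remark}

\begin{example}\label{ex:octa}
Let $\M$ be the graphic matroid of the octahedron. It comes from a real
arrangement with $\ell=4$. The three equatorial $4$-cycles $C_0,C_1,C_2$ are
connected flats which partition $E$. None of them is a flacet, because the
two poles are not adjacent. Give the edges of $C_j$ the weights
$4^j\cdot(1,1,1,-3)$, in $\Q$ or in $\F_p$ with $p>63$. A subset of $E$ has
weight zero only if it is a union of equators, and two equators span $\M$.
So the $C_j$ are the only nonempty proper flats of weight zero.

They cover $E$, so Theorem \ref{thm:by} does not apply for any choice of
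$H_0$. They form a balanced family, so Theorem \ref{thm:xie} does not apply
either. But no flacet is resonant, and Theorem \ref{thm:A} and Remark
\ref{rem:ps} give the vanishing.
\end{example}

\begin{example}\label{ex:fano}
Theorem \ref{thm:B} fails in characteristic $2$, even for real arrangements.
We use the known exceptional resonance of the non-Fano matroid (see
\cite{falk}). Its three-point lines are $014$, $234$, $025$, $135$, $036$,
$126$. Over $\F_4=\{0,1,\zeta,\zeta^2\}$ take
\[
\lambda=(0,1,\zeta,\zeta^2,1,\zeta,\zeta^2),\qquad\eta=(1,1,1,1,0,0,0).
\]
Both weights sum to zero on the six lines, and $\eta$ vanishes identically
on the other lines $45$, $46$, $56$. Hence $\omega_\lambda\omega_\eta=0$ and
$H^1(\M,\lambda)\ne0$. The nonempty proper connected flats of weight zero
are $\{0\}$ and the six lines. The real weight $(3,3,3,3,-4,-4,-4)$ has
positive sum on each of them, so they contain no balanced family.
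\end{example}

\subsection{Strategy for the proofs}

The theorems rest on two propositions, which are proved in
\S\ref{sec:proofs}. The first concerns the ideals
\[
J_r=\sum_{F\ni0,\ \rk F\ge r}A\cdot K_F,\qquad
A=J_1\supseteq\dots\supseteq J_{\ell+1}=K\supseteq J_{\ell+2}=0 .
\]
For a flat $F\ni0$, we view $\OS(\M/F)$ as a quotient of
$\bigwedge(e_1,\dots,e_n)$ by setting $e_i=0$ for $i\in F$.

\begin{proposition}\label{prop:filt}
For each $r$, multiplication induces an isomorphism of graded
$\bigwedge(e_1,\dots,e_n)$-modules
\[
\bigoplus_{F\ni0,\ \rk F=r}\OS(\M/F)\otimes K_F\ \xrightarrow{\ \simeq\ }\ J_r/J_{r+1}.
\]
\end{proposition}

\begin{proposition}\label{prop:harm}
In the setting of \S\ref{subsec:fan}, let $\lambda\in V_\C$ and suppose that
$u_Fv_F=\lambda_F$ for all $F$. Put
\[
D=D_{u,v},\qquad D^c=D_{-\bar v,\bar u},\qquad
\Theta=\{D,D^c\}=\sum_F(|u_F|^2-|v_F|^2)x_F ,
\]
so that $D^2=(D^c)^2=0$.
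\begin{itemize}
\item[(i)] If $\Theta=L$, then $H^k(B,D)=0$ for $k<\ell$.
\item[(ii)] If $\Theta=0$, then the complex $(B/\ker D^c,D)$ is acyclic.
\end{itemize}
\end{proposition}

Part (i) leads to Theorem \ref{thm:B} in \S\ref{subsec:B}, and part (ii) to
Theorem \ref{thm:C} in \S\ref{subsec:C}. The results over arbitrary rings
need only Proposition \ref{prop:filt}, and we deduce them now.

\begin{proof}[Proof of Theorem \ref{thm:A} and Corollary \ref{cor:A}]
The quotients $J_r/J_{r+1}$ are free abelian groups. So the $J_r\otimes R$
filter the Aomoto complex by subcomplexes. The last nonzero step is at most
$K\otimes R$, which lies in degree $\ell$. For $r\le\ell$, the $r$-th
quotient is the sum, over $F\in\dense$ of rank $r$, of $\beta(\M|F)$ copies
of $\OS(\M/F,\lambda)$, shifted into the degrees $r-1,\dots,\ell$. By
Proposition \ref{prop:homotopy}, $\mathfrak a_F$ annihilates the cohomology
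of these copies. The long exact sequences now give the corollary and
(a)$\Rightarrow$(b). The implication (b)$\Rightarrow$(c) is trivial.

Suppose that (a) fails. We must show that
$\operatorname{coker}\kappa=H^\ell((A/K)\otimes R)$ is nonzero. Cokernels
commute with base change. So we may divide by a maximal ideal, and assume
that $R$ is a field and $\mathfrak a_F=0$ for some $F\in\dense$. Choose such
an $F$ of least rank $r$. Then $(A/J_r)\otimes R$ is acyclic. Since $\ell$
is the top degree, we obtain a surjection
\[
H^\ell((A/K)\otimes R)\twoheadrightarrow H^\ell((A/J_{r+1})\otimes R)
\simeq H^\ell((J_r/J_{r+1})\otimes R).
\]
As $K_F\ne0$, it is enough to show that $\OS(\M/F,\lambda)$ has nonzero
cohomology in its top degree. Every component $\N$ of $\M/F$ has weight
zero. By the K\"unneth formula and (\ref{eq:cone}), that cohomology is
$\bigotimes_\N H^{\rk\N-1}(\N,\lambda)$. For generic weights on $\N$, over a
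rational function field, (a) holds, and the corresponding factor has
dimension $\beta(\N)>0$. The dimension of a cokernel cannot decrease under
specialization. This proves (c)$\Rightarrow$(a).

The last assertion of the theorem is Proposition \ref{prop:flacet}.
\end{proof}

\section{Proofs}\label{sec:proofs}

\subsection{The filtration}

We prove Proposition \ref{prop:filt}. Let $F\ni0$ be a flat of rank $r$ and
let $z\in K_F$. Then $z$ is a combination of monomials $e_S$ with
$S\sqcup\{0\}$ a basis of $F$. We first check that $z$ is killed, modulo
$J_{r+1}$, by the relations of $\OS(\M/F)$.

Let $i\in F\smallsetminus\{0\}$. Either $e_ie_S=0$, or $S\sqcup\{i\}$ is a
basis of $F$ and $e_ie_S\in\OS_F\subseteq(e_0)$. Hence $e_iz=0$ in $A$.

Let $C$ be a circuit of $\M/F$, and let $G$ be the closure of $F\cup C$.
Since $F$ is a flat, $|C|\ge2$, and so $\rk G=r+|C|-1>r$. The element
$(\partial e_C)z\in\OS(\M)$ is a combination of monomials
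$e_{C\smallsetminus\{j\}}e_S$ with $j\in C$. For each of them,
$(C\smallsetminus\{j\})\sqcup S\sqcup\{0\}$ is a basis of $G$. Moreover
$\partial((\partial e_C)z)=0$ by the Leibniz rule. Therefore
$(\partial e_C)z\in K_G\subseteq J_{r+1}$.

The maps in the proposition are thus well defined. They are surjective by
the definition of $J_r$. It remains to compare ranks. For a flat $G$,
M\"obius inversion gives the identity
$\sum_{F\supseteq G}\chi_{\M/F}(t)=t^{\rk(\M/G)}$ of characteristic
polynomials. At $t=-1$ it reads
\[
\sum_{F\supseteq G}(-1)^{\rk F-\rk G}\rank\OS(\M/F)=1 .
\]
We apply this to the closure $G$ of $X\cup\{0\}$, for each flat
$X\not\ni0$. With (\ref{eq:beta}) we get
\begin{align*}
\sum_{F\ni0}\rank K_F\cdot\rank\OS(\M/F)
&=\sum_{X\not\ni0}\rank\OS_X\sum_{F\supseteq X\cup\{0\}}
(-1)^{\rk F-\rk X-1}\rank\OS(\M/F)\\
&=\sum_{X\not\ni0}\rank\OS_X=\rank A .
\end{align*}
So the sources and the targets of our surjections have the same total rank.
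Each kernel therefore has rank zero. Being a subgroup of a free abelian
group, it vanishes. \qed

\subsection{K\"ahler identities}

We prove Proposition \ref{prop:harm}. By Theorem \ref{thm:HR}, there is a
real operator $\Lambda$ of degree $-2$ on $B$, preserving each summand
$\CH_\sigma\theta_\sigma$, such that $[L,\Lambda]=k-\ell$ on $B^k$. This
makes $B$ a representation of $\mathfrak{sl}_2$. Let
$w=\exp(L)\exp(-\Lambda)\exp(L)$ be the Weyl element. If $\xi$ is a lowest
weight vector of weight $-r$ in a finite dimensional representation, then
\begin{equation}\label{eq:weyl}
w\,\frac{L^s\xi}{s!}=(-1)^s\frac{L^{r-s}\xi}{(r-s)!}\qquad(0\le s\le r).
\end{equation}

Define a symmetric bilinear form on $B$ by declaring distinct summands
orthogonal and putting $(f\theta_\sigma,g\theta_\sigma)=\deg_\sigma(fg)$.
Here $\deg_\sigma$ is zero outside the top degree. For $F\notin\sigma$ with
$\sigma\cup\{F\}\in\Sigma$ we have
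$\deg_{\sigma\cup\{F\}}(f)=\deg_\sigma(x_Ff)$, as one checks on the monomial
of a maximal cone. The signs occurring in $a_F\theta_\sigma$ and in
$b_F\theta_{\sigma\cup\{F\}}$ agree. Hence
\begin{equation}\label{eq:adj}
(a_Fy,z)=(y,b_Fz)\qquad(y,z\in B).
\end{equation}
Let $\varepsilon$ act by $(-1)^j$ on $\CH^j_\sigma\theta_\sigma$, and set
\[
\langle y,z\rangle=(\varepsilon y,w\bar z).
\]

\begin{proposition}\label{prop:kahler}
This is a positive definite Hermitian form, and the adjoints with respect to
it are
\[
a_F^*=[\Lambda,b_F],\qquad b_F^*=-[\Lambda,a_F].
\]
\end{proposition}

\begin{proof}
Fix $\sigma$ and put $m=\ell-|\sigma|$. Let $\xi,\eta\in\CH_\sigma\otimes\C$
be primitive of degrees $i,i'$, and let $0\le s\le m-2i$ and
$0\le s'\le m-2i'$. By (\ref{eq:weyl}), the number
$\langle L^s\xi\theta_\sigma,L^{s'}\eta\theta_\sigma\rangle$ vanishes unless
$i+s=i'+s'$. In that case it is a positive multiple of
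$(-1)^{i'}\deg_\sigma(L^{m-i-i'}\xi\bar\eta)$. This is zero for $i\ne i'$ by
primitivity. For $i=i'$ it is a positive definite Hermitian form, by Theorem
\ref{thm:HR}. The first assertion follows from the Lefschetz decomposition.

Let $T$ be $a_F$ or $b_F$. It has degree one and commutes with $L$, so it is
a highest weight vector of weight $1$ in $\operatorname{End}B$. Then
$T'=[\Lambda,T]$ is a lowest weight vector with $[L,T']=T$. By
(\ref{eq:weyl}), $wT'w^{-1}=T$, that is, $w^{-1}Tw=[\Lambda,T]$. Now
$\varepsilon$ commutes with $a_F$ and anticommutes with $b_F$, and all these
operators are real. So (\ref{eq:adj}) gives
\begin{align*}
\langle a_Fy,z\rangle&=(\varepsilon y,b_Fw\bar z)=\langle y,w^{-1}b_Fwz\rangle,\\
\langle b_Fy,z\rangle&=-(\varepsilon y,a_Fw\bar z)=-\langle y,w^{-1}a_Fwz\rangle .
\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:harm}]
Proposition \ref{prop:kahler} gives $D^*=[\Lambda,D^c]$ and
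$(D^c)^*=-[\Lambda,D]$. Consider the positive semidefinite operators
$\Box=\{D,D^*\}$ and $\Box^c=\{D^c,(D^c)^*\}$. We have
\[
[\Lambda,\Theta]=\{D,[\Lambda,D^c]\}+\{[\Lambda,D],D^c\}=\Box-\Box^c .
\]

(i) If $\Theta=L$, then $\Box=\Box^c+(\ell-k)$ on $B^k$. For $k<\ell$ this
is positive definite, so $H^k(B,D)\simeq\ker(\Box|_{B^k})=0$.

(ii) If $\Theta=0$, then $\Box=\Box^c$, and $D$ anticommutes with $D^c$. So
does $D^*$, because $\{D^*,D^c\}=[\Lambda,(D^c)^2]=0$. Hence $D$ and $D^*$
act on $B/\ker D^c$, and $\Box$ is null-homotopic there. On the other hand,
$B=\ker\Box\oplus\operatorname{im}\Box$ and
$\ker\Box=\ker\Box^c\subseteq\ker D^c$. So $\Box$ is surjective, hence
bijective, on $B/\ker D^c$. This complex is therefore acyclic.
\end{proof}

We shall apply the proposition through an elementary observation. For any
$\lambda\in V_\C$ and $h\in\R^\FF$, there are $u,v\in\C^\FF$ with
\begin{equation}\label{eq:uv}
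u_Fv_F=\lambda_F,\qquad|u_F|^2-|v_F|^2=h_F\qquad(F\in\FF).
\end{equation}
When $\lambda_F=0$, we have $u_F\ne0$ exactly if $h_F>0$, and $v_F\ne0$
exactly if $h_F<0$.

\subsection{Balanced families}\label{subsec:B}

We prove Theorem \ref{thm:B}. We may assume $\ell\ge1$. Passing to a
localization or a residue field can only shrink $\RR(\lambda)$, so it does
not increase $d(\lambda)$. Over a local ring, a bounded complex of finite
free modules is homotopy equivalent to one whose ranks are its Betti numbers
over the residue field. So we may assume that $R$ is a field. Embedding
$\Q(\lambda_0,\dots,\lambda_n)$ in $\C$, we may take $R=\C$. We write $\RR$,
$\RR_0$, $d$ for $\RR(\lambda)$, $\RR_0(\lambda)$, $d(\lambda)$.

A nonempty family of flacets is balanced exactly when its vectors $\ee_F$
satisfy a linear relation in $N_\R$ with positive coefficients. Consider the
cone generated by the $\ee_F$ with $F\in\RR$. A generator $\ee_F$ lies in
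its lineality space exactly when $F\in\RR_0$. The lineality space is a face,
so there is $\delta\in V_\R$ with
\[
\delta_F=0\quad(F\in\RR_0),\qquad\delta_F>0\quad(F\in\RR\smallsetminus\RR_0).
\]

In constructing $\Sigma$, we put the rays in $\RR_0$ last. Let
$\tau\in\Sigma$ be a nonempty subset of $\RR_0$, and let $\gamma$ be the
smallest cone of the coarse Bergman fan containing it. The first ray of
$\gamma$ belongs to $\tau$, so all rays of $\gamma$ lie in $\RR_0$. Hence
\begin{equation}\label{eq:size}
|\tau|\le d\qquad\text{for all $\tau\in\Sigma$ with $\tau\subseteq\RR_0$.}
\end{equation}

For disjoint subsets $\tau,P\subseteq\RR_0$, put
\[
D^{\tau,P}=\sum_{F\notin\RR_0}(\lambda_Fa_F+b_F)+\sum_{F\in P}b_F
+\sum_{F\in\RR_0\smallsetminus(\tau\cup P)}a_F .
\]
Its square is $\sum_F\lambda_Fx_F=0$. It involves no $a_F$ or $b_F$ with
$F\in\tau$. So $C(\tau,P)=(\theta_\tau B,D^{\tau,P})$ is a direct summand of
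the complex $(B,D^{\tau,P})$. By Proposition \ref{prop:model},
$C(\emptyset,\RR_0)$ computes $H^\bullet(\M,\lambda)$. Thus the theorem is a
special case of the following.

\begin{proposition}
$H^k(C(\tau,P))=0$ for $k<\ell-d+|\tau|$.
\end{proposition}

\begin{proof}
We use induction on $|P|$, for all $\tau$ at once. If $\tau\notin\Sigma$,
the complex is zero. So assume $\tau\in\Sigma$.

Let $P=\emptyset$. Take $\mu$ as in (\ref{eq:convex}), and put
$h_F=c_F-\mu_F-t\delta_F$ with $t\gg0$. Then $h$ is zero on $\tau$, positive
on $\RR_0\smallsetminus\tau$, and negative on $\RR\smallsetminus\RR_0$.
Choose $u,v$ as in (\ref{eq:uv}). By these signs, $D_{u,v}$ is a rescaling
of $D^{\tau,\emptyset}$. Moreover $\Theta=\sum_Fh_Fx_F=L$. Proposition
\ref{prop:harm}(i) gives vanishing for $k<\ell$, which is enough by
(\ref{eq:size}).

Now let $P=P'\sqcup\{G\}$ and $\tau'=\tau\sqcup\{G\}$. Then
\[
D^{\tau,P'}=D^{\tau',P'}+a_G,\qquad D^{\tau,P}=D^{\tau',P'}+b_G .
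\]
Let $C'$ be the sum of the summands of $B$ with $\sigma\supseteq\tau$ and
$G\notin\sigma$, with differential $D^{\tau',P'}$. There are exact sequences
of complexes
\begin{gather*}
0\to C(\tau',P')\to C(\tau,P')\to C'\to0,\\
0\to C'\to C(\tau,P)\to C(\tau',P')\to0 .
\end{gather*}
(They are analogues of the restriction and residue sequences in
\cite[\S2]{xie}.) Let $k<\ell-d+|\tau|$. By induction, the groups
$H^k(C(\tau,P'))$, $H^k(C(\tau',P'))$ and $H^{k+1}(C(\tau',P'))$ vanish. The
first sequence gives $H^k(C')=0$, and then the second gives
$H^k(C(\tau,P))=0$.
\end{proof}

\subsection{Deformation of the weights}\label{subsec:C}

We prove Theorem \ref{thm:C}. As before, we may assume $\ell\ge1$ and
$R=\C$.

\begin{proposition}\label{prop:twistor}
Let $\lambda\in V_\C$ and $\RR=\RR(\lambda)$. Let $\mu\in V_\R$ satisfy
$\mu_F=0$ for $F\in\RR$. For $t\in\C$ put
$\lambda(t)=\lambda+t\mu-t^2\bar\lambda$. If $\RR(\lambda(t))=\RR$, then
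$H^k(\M,\lambda(t))\simeq H^k(\M,\lambda)$ for all $k$.
\end{proposition}

\begin{proof}
Choose $u,v$ as in (\ref{eq:uv}) with $h_F=\mu_F$. Then $\Theta=0$, and
$u_F=v_F=0$ for $F\in\RR$. Put $b_\RR=\sum_{F\in\RR}b_F$. By (\ref{eq:ab}),
the operators $D$, $D^c$, $b_\RR$ square to zero and anticommute pairwise.
So
\[
\nabla_t=D+tD^c+b_\RR
\]
is a differential, and $Z=\ker D^c$ is a subcomplex.

On $B/Z$, the operator $\nabla_t$ acts as $D+b_\RR$. Grade $B$ by
$|\sigma\cap\RR|$. Both $D$ and $D^c$ preserve this grading, and $b_\RR$
lowers it. By Proposition \ref{prop:harm}(ii), $(B/Z,\nabla_t)$ thus has a
finite filtration with acyclic quotients. Hence
\[
H^k(B,\nabla_t)\simeq H^k(Z,D+b_\RR),
\]
and the right side does not depend on $t$.

The coefficients of $(a_F,b_F)$ in $\nabla_t$ are $(0,1)$ for $F\in\RR$, and
$(u_F-t\bar v_F,\ v_F+t\bar u_F)$ otherwise. In both cases their product is
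$\lambda(t)_F$. If $\RR(\lambda(t))=\RR$, every $b_F$ has a nonzero
coefficient, and Proposition \ref{prop:model} gives
$H^k(B,\nabla_t)\simeq H^k(\M,\lambda(t))$. This holds in particular for
$t=0$.
\end{proof}

Now let $\RR(\lambda)=\RR(\lambda')=\RR$. Fix $\mu\in V_\R$ with
$\RR(\mu)=\RR$, for instance a generic real combination of
$\operatorname{Re}\lambda$ and $\operatorname{Im}\lambda$. Proposition
\ref{prop:twistor} with $t=1$ lets us replace $\lambda$ by
$\mu+2\sqrt{-1}\operatorname{Im}\lambda$. A second application, with
$t=\sqrt{-1}$, replaces this weight by $(2+\sqrt{-1})\mu$. Both steps are
allowed, since both new weights have exactly the resonant flacets $\RR$. The
same argument applies to $\lambda'$, with the same $\mu$. Therefore
\[
H^k(\M,\lambda)\simeq H^k(\M,(2+\sqrt{-1})\mu)\simeq H^k(\M,\lambda'),
\]
which proves Theorem \ref{thm:C}. \qed

\end{document}
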